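\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint,enumerate}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\one}{\mathbf 1}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Partial Regularity for the Two-Phase Stefan Problem]{Partial Regularity of the Free Boundary in the Two-Phase Stefan Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a partial regularity theorem for weak solutions to the two-phase Stefan problem,
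\[
\partial_t(c_+u^+-c_-u^-+\chi)=\Delta u,
\]
in every dimension $n\ge2$. If the initial interface has zero volume, then the free boundary is a $C^{1,\gamma}$-hypersurface in space-time, on which the Stefan condition holds pointwise, outside a closed singular set. This set carries no heat flux from either phase, and its projection to space has Lebesgue measure zero. No flatness, monotonicity or non-degeneracy is assumed. The proof views the problem as a broken heat equation, and freezes the ratio of the two fluxes at its Lebesgue points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{section:intro}

We study the free boundary of weak solutions to the two-phase Stefan problem,
\begin{equation}\label{eq:main}
\partial_t(c_+u^+-c_-u^-+\chi)=\Delta u,
\end{equation}
where $c_\pm$ are positive constants, $u^\pm=\max\{\pm u,0\}$, and $\chi\in[0,1]$ equals $1$ where $u>0$ and $0$ where $u<0$. Here $u$ is the temperature and $\chi$ is the liquid fraction. The free boundary $\Gamma$ separates the liquid from the solid, and formally it advances into the solid with normal speed $|\nabla u^+|-|\nabla u^-|$.

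Weak solutions exist for all time, but $\Gamma$ may develop singularities, for instance when two fronts collide. In the one-phase problem $\Gamma$ moves in one direction only. An integration in time then leads to an obstacle problem, whose regularity theory applies to every solution. With two phases a point can melt and freeze repeatedly, and this reduction is lost. The regularity results known to us either assume that $\Gamma$ is already Lipschitz or flat, or concern special data or short times. They leave open how much of the free boundary of a general weak solution is regular.

Our main result (Theorem \ref{theorem:main}) says that almost all of it is. Assume that the initial interface has zero volume. Then outside a closed set $\Sigma$, the free boundary is a $C^{1,\gamma}$-hypersurface in space-time, $\nabla u$ is continuous up to it from both sides, and the Stefan condition holds pointwise. The set $\Sigma$ is small in two ways. First, its projection to $\R^n$ is a null set: almost every material point changes phase locally finitely often, and always at a regular point. Second, $\Sigma$ is a null set for both heat fluxes
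\[
\mu_\pm=\Delta u^\pm-c_\pm\partial_tu^\pm .
\]
To the best of our knowledge, this is the first partial regularity theorem for the free boundary of general weak solutions to \eqref{eq:main} in more than one space dimension. We do not address higher regularity of the regular part.

The starting point is an idea of Kim \cite{Kim}, which originates in his work with Lee and Shahgholian \cite{KLS}. They consider the broken equation $\operatorname{div}(a_+\nabla u^+-a_-\nabla u^-)=0$ with $a_-=\kappa a_+$. They freeze the ratio $\kappa$ at a point $z$, and show that $u^+-\kappa(z)u^-$ is almost harmonic near $z$. This takes the place of monotonicity formulae. Equation \eqref{eq:main} is also broken across $\{u=0\}$, with ratio $\kappa=d\mu_+/d\mu_-$. This ratio is unknown and merely measurable, but it can still be frozen at its Lebesgue points. If $\kappa(z)=1$, the time integrals of $u$ are asymptotically harmonic. If $1<\kappa(z)\le\infty$, then $\kappa(z)^{-1}u^+-u^-$ carries asymptotically no flux, so that
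\[
\partial_t\chi=\mu_+-\mu_-\approx\big(1-\kappa(z)^{-1}\big)\mu_+ .
\]
This is a one-phase problem, and the obstacle problem reappears in the blow-up. The case $\kappa(z)<1$ is symmetric. In all cases we find cylinders in which $\Gamma$ is close to a moving hyperplane.

Two difficulties remain. The blow-up controls the phases only in measure, so we have to exclude small particles of one phase inside the other (Theorem \ref{theorem:pure}). Moreover, it controls $u$ only after integration in time. The fluxes may therefore be very large at some times and vanish at others, and we cannot verify pointwise non-degeneracy or monotonicity in a cone of space-time directions. For this reason we prove an $\e$-regularity theorem in which time is measured by the heat that has crossed the interface (Theorem \ref{theorem:reg}). It implies that a flat free boundary is regular outside a set of small flux (Theorem \ref{theorem:flat}).

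Let us now review earlier work. Weak solutions go back to Kamenomostskaya and Ole\u{\i}nik; see \cite{Ol} and the monograph \cite{Me}, which also constructs classical solutions for short times. The temperature is continuous \cite{CE,DB}, and the mushy region $\{0<\chi<1\}$ does not grow \cite{GZ}. For one phase, the reduction to the obstacle problem is due to Duvaut \cite{Du}, the regularity theory to Caffarelli \cite{C77}, and the sharp size of the singular set to Figalli, Ros-Oton and Serra \cite{FRS}.

For two phases, the closest results are those of Athanasopoulos, Caffarelli and Salsa \cite{ACS1,ACS2}. They proved that Lipschitz free boundaries are $C^1$ under a non-degeneracy condition, that corners may persist without it, and that free boundaries which are flat in the sense of $\e$-monotonicity are $C^1$. Koch \cite{Ko} obtained higher regularity of classical solutions. Nochetto \cite{No} treated a class of data that force non-degeneracy, and Choi and I.~Kim \cite{CK} studied regularisation near initial interfaces with small Lipschitz constant.

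We borrow several further ideas. Blowing up at Lebesgue points of a Radon--Nikodym derivative is the method of Kenig, Preiss and Toro \cite{KPT} for two-phase harmonic measure; see \cite{MP} for caloric measure and \cite{GS} for two different operators. Our improvement of flatness follows the scheme of De Silva \cite{DS}. Profiles with time-dependent slopes were used by De Silva, Forcillo and Savin \cite{DFS} for the one-phase problem, and intrinsic time scales appear in \cite{CJK,CK}. Theorem \ref{theorem:pure} is in the spirit of the clean-up lemma of \cite{CKL}.

The plan of the paper is the following. Section \ref{section:notation} fixes the setting. Section \ref{section:pure} gives a criterion for a ball to contain only one phase. Section \ref{section:reg} contains the $\e$-regularity theorem, which is applied to flat free boundaries in Section \ref{section:flat}. The main theorem is stated and proved in Section \ref{section:sing}.

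\section{Notation and Standing Assumptions}\label{section:notation}

Let $n\ge2$. We write $x=(x',x_n)$, $\pi(x,t)=x$ and $Q_r=B_r\times(-r^2,0]$, and $B_r'$ denotes a ball in $\R^{n-1}$. The operators $\nabla$ and $\Delta$ act in space. Constants that depend only on $n$ and $c_\pm$ are called universal.

Let $\Omega\subset\R^n$ be open. A \emph{solution} is a pair $u\in C(\Omega\times[0,T))$, $\chi\in L^\infty(\Omega\times(0,T))$ such that $\one_{\{u>0\}}\le\chi\le\one_{\{u\ge0\}}$ a.e.\ and \eqref{eq:main} holds in the sense of distributions. No lateral boundary condition is imposed. By \cite{CE,DB}, this class contains the usual bounded weak solutions with continuous initial temperature. We write $E=c_+u^+-c_-u^-+\chi$ for the enthalpy.

The functions $u^\pm$ are continuous and solve a heat equation where they are positive, so they are subsolutions. Hence $\mu_\pm$ are nonnegative Radon measures. We put $\mu=\mu_++\mu_-$ and note that
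\begin{equation}\label{eq:flux}
\partial_t\chi=\mu_+-\mu_- .
\end{equation}
Test the definition of $\mu_\pm$ with products $\zeta(x)\eta(t)$. Since $u$ is continuous, we find that $\mu$ charges no time slice, is locally finite up to $t=0$, and satisfies, for $J=[t_1,t_2]$,
\begin{equation}\label{eq:int}
\Delta\int_Ju^\pm\,dt=\pi_*(\mu_\pm|_{\Omega\times J})+c_\pm\big(u^\pm(t_2)-u^\pm(t_1)\big).
\end{equation}
Thus $t\mapsto\chi(t)$ is continuous from $[0,T)$ to $L^1_{loc}(\Omega)$, and
\begin{equation}\label{eq:int2}
\Delta\int_Ju\,dt=E(t_2)-E(t_1).
\end{equation}
From \eqref{eq:int} and from the local maximum estimate for subsolutions we get
\begin{align}
\mu_\pm(B_{r/2}\times J)&\le Cr^{-2}\iint_{B_r\times J}u^\pm+Cr^n\sup_{B_r\times J}u^\pm,\label{eq:mass}\\
\int_J\sup_{B_{r/2}}u^\pm\,dt&\le Cr^{-n}\iint_{B_r\times J}u^\pm+Cr^2\sup_{B_r\times J}u^\pm.\label{eq:mean}
\end{align}
The last term in \eqref{eq:mean} accounts for the first $r^2$ units of time. Any other fixed ratio of the radii may be used.

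By \eqref{eq:flux} and slicing \cite[Section 3.11]{AFP}, $\chi(x,\cdot)$ has locally bounded variation in $[0,T)$ for a.e.\ $x$. Moreover $\partial_t\chi$ and its positive and negative parts are the integrals in $x$ of the corresponding one-dimensional measures. In particular, $\pi_*|\partial_t\chi|$ is absolutely continuous.

The liquid phase $\cL$ is the largest open subset of $\Omega\times(0,T)$ on which $\chi=1$ a.e., and the solid phase $\cS$ is the largest one on which $\chi=0$ a.e. The \emph{free boundary} $\Gamma$ is the complement of $\cL\cup\cS$ in $\Omega\times(0,T)$. It supports $\mu$, and $u$ vanishes on it. Given a function $y(x,t)$, we say that \emph{the front lies within $d$ of $\{y=0\}$} in a set $A$ if $A\cap\{y>d\}\subset\cL$ and $A\cap\{y<-d\}\subset\cS$.

A point of $\Gamma$ is \emph{regular} if, in a neighbourhood of it and after a rotation in space,
\begin{enumerate}[(i)]
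\item $\cL=\{x_n>f(x',t)\}$ and $\cS=\{x_n<f(x',t)\}$, where $f$ is of class $C^{1,\gamma}$ in $(x',t)$ for some $\gamma>0$;
\item $\nabla u$ extends continuously to $\Gamma$ from each side, and $|\nabla u^+|+|\nabla u^-|>0$ on $\Gamma$;
\item $\Gamma$ advances into $\cS$ with normal speed $|\nabla u^+|-|\nabla u^-|$.
\end{enumerate}
The set $\cR$ of regular points is open in $\Gamma$, and $\Sigma=\Gamma\setminus\cR$ is the \emph{singular set}. Our only assumption on the data is used in Section \ref{section:sing}, and reads
\begin{equation}\label{eq:H}
\chi(0)=\one_{D_0}\text{ a.e., for an open set $D_0\subset\Omega$ with }|\Omega\cap\partial D_0|=0 .
\end{equation}
It holds, for example, if the initial temperature vanishes only on a null set.

To \emph{rescale by $r$} means to replace $(u,\chi)$ by $(u,\chi)(rx,r^2t)$. This gives a solution, and it multiplies the fluxes of corresponding sets by $r^{-n}$. The pair $(-u,1-\chi)$ is also a solution, with $c_+$ and $c_-$ exchanged, so each statement has a counterpart with the phases reversed. Standard linear theory (Harnack's inequality, Hopf's lemma, Schauder estimates) is used freely; see \cite{Li}.

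\section{Purity of Phases}\label{section:pure}

Here we show that a ball which receives little cooling stays liquid. If it is only almost liquid, but receives a definite amount of heat, then it becomes exactly liquid.

\begin{theorem}\label{theorem:pure}
For each $H>0$ there is $\e>0$, depending only on $n$, $c_\pm$ and $H$, with the following property. Let $J=[t_1,t_2]$, and suppose that $\sup_{B_1\times J}u^-\le\e$ and $\iint_{B_1\times J}u^-\le\e$. Assume that either
\begin{enumerate}[(a)]
\item $\chi(t_1)=1$ a.e.\ in $B_1$, or
\item $\sup_{B_1\times J}|u|\le\e$, $\int_{B_1}(1-\chi(t_1))\le\e$, and $\int_Ju\,dt\ge H$ in $B_{1/2}$.
\end{enumerate}
Then $\chi(t_2)=1$ a.e.\ in $B_{1/2}$.
\end{theorem}

\begin{remark}\label{remark:pure}
If $\chi(t_0)=1$ a.e.\ near $x_0$, then (a) and the continuity of $u$ show that $\chi=1$ near $x_0$ for a short time after $t_0$. Hence a point belongs to $\cL$ as soon as $\chi=1$ a.e.\ in a backward neighbourhood of it.
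\end{remark}

\begin{proof}[Proof of Theorem \ref{theorem:pure}]
We may assume $t_1<t_2$. Fix $x_0\in B_{1/2}$, and put $r_k=2^{-k-2}$ and $B^k=B_{r_k}(x_0)$. In case (a) let $s_k=t_1$. In case (b) let $s_k$ be the last time for which $\int_{s_k}^{t_2}u(x_0,t)\,dt=Hr_k^2$; this sequence is increasing. Set $J_k=[s_k,t_2]$ and
\[
U_k=r_k^{-2}\int_{J_k}\sup_{B^k}u^-\,dt,\qquad V_k=\sup_{t\in J_k}\fint_{B^k}(1-\chi(t)),\qquad \e_k=\sup_{B^k\times J_k}u^- .
\]
By \eqref{eq:flux}, \eqref{eq:mass} and \eqref{eq:mean}, $U_0+V_0\le C\e$. Since $u^-=u^-(1-\chi)$, \eqref{eq:mean} gives
\begin{equation}\label{eq:U}
U_{k+1}\le CV_kU_k+C\e_k .
\end{equation}
Suppose that a.e.\ point of $B^{k+1}$ has $\chi=1$ at some time in $[s_k,s_{k+1}]$. Then for $t\in J_{k+1}$, $1-\chi(x,t)$ is at most the negative variation of $\chi(x,\cdot)$ on $J_k$. By \eqref{eq:flux} and \eqref{eq:mass},
\begin{equation}\label{eq:V}
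V_{k+1}\le Cr_k^{-n}\mu_-(B^{k+1}\times J_k)\le C_1(U_k+\e_k).
\end{equation}

The supposition is true in case (a). We claim that it is true in case (b) if $U_k\le\delta$ and $V_k\le2C_1\delta$, where $\e\le\delta$ and $\delta$ is small in terms of $H$. Indeed, $W=r_k^{-2}\int_{s_k}^{s_{k+1}}u\,dt$ satisfies $W(x_0)=\frac34H$ and $W\ge-\delta$ in $B^k$. By \eqref{eq:int2}, $r_k^2(\fint_{B^k}|\Delta W|^n)^{1/n}\le C\delta^{1/n}$. Harnack's inequality gives $W\ge cH-C\delta^{1/n}>0$ in $B^{k+1}$. So for each $x\in B^{k+1}$, $u(x,\cdot)$ is positive on a subinterval of $[s_k,s_{k+1}]$, which proves the claim.

Choose $\delta$ small and then $\e$ much smaller. By induction, \eqref{eq:U} and \eqref{eq:V} give $U_k\le\delta$, $V_k\le2C_1\delta$ and $U_{k+1}\le\frac12U_k+C\e_k$ for all $k$.

Next, $u^-(x_0,\cdot)$ vanishes on $\bigcap_kJ_k$. If this interval has positive length, this follows from $U_k\le\delta$; otherwise it follows from $\int_{J_k}u(x_0,t)\,dt>0$. Thus $\e_k\to0$, and so $U_k\to0$ and $V_k\to0$. Since $x_0$ is arbitrary, Lebesgue's differentiation theorem completes the proof.
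\end{proof}

\begin{corollary}\label{corollary:tau}
Let $D\Subset\Omega$ be a ball, and suppose that $\chi(t_1)=0$ a.e.\ in $D$ for some $t_1\ge0$. Define
\[
\tau(x)=\inf\{t>t_1:u(x,t)>0\},
\]
with $\tau(x)=T$ if there is no such time. Then for a.e.\ $x\in D$ we have $\tau(x)>t_1$ and $\{x\}\times(t_1,\tau(x))\subset\cS$. If in addition $\tau(x)<T$, then $(x,\tau(x))\in\Gamma$, and $\chi(x,\cdot)$ jumps from $0$ to $1$ at $\tau(x)$.
\end{corollary}

\begin{proof}
Remark \ref{remark:pure} gives $\tau>t_1$. Let $t_2>t_1$ be rational, and let $x_0\in\{\tau>t_2\}$ be a density point of this set. Put $U(r)=r^{-2}\int_{t_1}^{t_2}\sup_{B_r(x_0)}u^+\,dt$. By \eqref{eq:mean}, $U(r/2)\le o(1)U(r)+o(1)$ as $r\to0$, so $U(2^{-k})\to0$. We apply Theorem \ref{theorem:pure}(a), with the phases reversed, on each interval $[t_1,t]$ with $t\le t_2$. It shows that $\{x_0\}\times(t_1,t_2)\subset\cS$, and the first assertion follows.

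If $\tau(x)<T$, then $u(x,\cdot)$ is positive on intervals that accumulate at $\tau(x)$ from the right. So $(x,\tau(x))\in\overline\cL\cap\overline\cS$, and the right limit of $\chi(x,\cdot)$, which exists for a.e.\ $x$, equals $1$.
\end{proof}

\section{Regular Part of Free Boundary}\label{section:reg}

In this section $\beta\in(0,\frac1{16}]$ is fixed, and constants may depend on it. Solutions are defined in a neighbourhood of the closure of each cylinder that we consider.

A \emph{weight} is a positive Lipschitz function $m(t)$. It defines a new time $s(t)=\int_0^tm$, and we set
\[
I_r=\{t:-r<s(t)\le0\},\qquad\cC_r=B_r\times I_r .
\]
Whenever $I_r$ appears, it is understood that $\int_{I_r}m=r$. A \emph{profile} consists of a unit vector $\nu$, a function $b(t)$ and two nonnegative Lipschitz functions $\alpha_\pm(t)$. We write
\[
y=x\cdot\nu-b(t),\qquad P=\alpha_+y^+-\alpha_-y^-,\qquad a=\alpha_++\alpha_- .
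\]
The profile is \emph{exact} if $b'=\alpha_--\alpha_+$, which means that $\partial_t\one_{\{y>0\}}=\Delta P$. The solution is \emph{$d$-flat in $\cC_r$} if, in $\cC_r$, the front lies within $d$ of $\{y=0\}$ and
\[
|u-P|\le dm,\qquad r^3|\alpha_\pm'|\le dm .
\]
When we rescale by $r$, we replace $m$, $\alpha_\pm$, $b$ by $rm(r^2t)$, $r\alpha_\pm(r^2t)$, $b(r^2t)/r$. Then $d$-flatness in $\cC_r$ becomes $(d/r)$-flatness in $\cC_1$.

\begin{theorem}\label{theorem:reg}
There is $\e_1>0$, depending only on $n$, $c_\pm$ and $\beta$, with the following property. Let $m$ be a weight and $O$ an open set. Suppose that for each $z\in\Gamma\cap O$, after $z$ is translated to the origin, the solution is $\e_1$-flat in $\cC_1$ with respect to a profile with $\nu=e_n$, and that for all $t\in I_1$,
\begin{equation}\label{eq:adm}
|b|\le\tfrac14,\qquad a\le\beta m,\qquad|m'|\le m\le\e_1^2,\qquad\int_t^0(\beta m-a)\le\e_1\int_t^0m .
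\end{equation}
Then $\Gamma\cap O\subset\cR$.
\end{theorem}

\begin{remark}
The constant $\e_1$ does not depend on any lower bound for $m$, and either slope $\alpha_\pm$ may vanish.
\end{remark}

Since $m$ is small, the front hardly moves during one unit of the original time. Each phase can therefore be analysed with the following linear estimate.

\begin{lemma}\label{lemma:lin}
Let $0<d\le r/8$, $A_\pm\ge0$ and $\delta\ge A_\pm d$. Suppose that in $Q_r$ the front lies within $d$ of $\{x_n=0\}$, and $|u-(A_+x_n^+-A_-x_n^-)|\le\delta$. Then the following hold with $L=C\delta/r$ and $C$ universal.
\begin{enumerate}[(i)]
\item $(A_\pm-L)^+(\pm x_n-d)^+\le u^\pm\le(A_\pm+L)(\pm x_n+d)^+$ in $Q_{r/2}$.
\item There are $\tilde A_\pm\ge0$ with $|\tilde A_\pm-A_\pm|\le L$ such that, for $\rho\le r/4$,
\[
|u-(\tilde A_+x_n^+-\tilde A_-x_n^-)|\le C(A_++A_-+L)d+C\delta\rho^2/r^2\quad\text{in }Q_\rho .
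\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take $r=1$. It suffices to treat $u^+$. Let $v_\pm(x,t)=u^+(x\pm de_n,t)$, so that $|v_\pm-A_+x_n|\le2\delta$ in $G=Q_{7/8}\cap\{x_n>0\}$. In $G$, $v_-$ is a subsolution that vanishes on $\{x_n=0\}$, and $v_+$ is a nonnegative solution. Let $g$ be the solution in $G$ with data $0$ on $\{x_n=0\}$ and $1$ on the rest of the parabolic boundary. Then $v_-\le A_+x_n+2\delta g$ and $v_+\ge A_+x_n-2\delta g$. Since $g\le Cx_n$ in $Q_{5/8}$, (i) follows.

Let $h$ be the solution in $Q_{3/8}\cap\{x_n>0\}$ with data $0$ on $\{x_n=0\}$ and $v_+-A_+x_n$ on the rest of the parabolic boundary. By (i) and the maximum principle,
\[
0\le v_+-A_+x_n-h\le2(A_++L)d .
\]
By odd reflection, $|\partial_nh(0)|\le C\delta$ and $|h-\partial_nh(0)x_n|\le C\delta\rho^2$ in $Q_\rho$. This proves (ii) for $x_n>d$, with $\tilde A_+=(A_++\partial_nh(0))^+$. For $x_n\le d$ we use (i).
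\end{proof}

\begin{remark}\label{remark:interp}
We shall turn the constants from (ii) into a profile as follows. Let $t_k=t_0-k\rho^2$, and let $|m'|\le m$. Suppose that $|u-(A_+^ky^+-A_-^ky^-)|\le\delta m$ for $t_k-2\rho^2<t\le t_k$, in a region where $|y|\le C\rho$ and which at each time contains points with $y=\pm\rho/2$. Then $|A_\pm^{k+1}-A_\pm^k|\le C\delta m/\rho$. Hence the piecewise linear functions with $\alpha_\pm(t_k)=A^k_\pm$ satisfy $|u-P|+\rho^3|\alpha_\pm'|\le C\delta m$ in that region.
\end{remark}

We also need the comparison principle. We recall its proof, which is the duality argument of \cite{Ol}.

\begin{lemma}\label{lemma:comp}
Let $Z=(-1,1)^n$, $\underline u\in C(\overline Z\times[t_1,t_2])$ and $\underline\chi\in C([t_1,t_2];L^1(Z))$, with $\one_{\{\underline u>0\}}\le\underline\chi\le\one_{\{\underline u\ge0\}}$. Suppose that their enthalpy satisfies $\partial_t\underline E\le\Delta\underline u$ in the sense of distributions. If $\underline u\le u$ on $\partial Z\times[t_1,t_2]$ and $\underline E(t_1)\le E(t_1)$, then $\underline E\le E$.
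\end{lemma}

\begin{proof}
We have $\underline u-u=g(\underline E-E)$ with $0\le g\le C$. Take smooth $g_j\ge1/j$, constant near $\partial Z$, with $\|g_j-g\|_{L^2}\le C/j$. Let $\phi_0$ be positive in $Z$, with a smooth odd periodic extension. Given $t_0\in(t_1,t_2]$, solve $\partial_t\phi+g_j\Delta\phi=0$ backwards, with $\phi(t_0)=\phi_0$ and $\phi=0$ on $\partial Z$. Then $\phi>0$ in $Z$, and $\iint g_j|\Delta\phi|^2\le\int|\nabla\phi_0|^2$.

Test with $G(\phi)$, where $G$ is smooth and convex, $G=0$ on $[0,\delta]$ and $G'=1$ on $[2\delta,\infty)$. As $\delta\to0$, the measures $G''(\phi)|\nabla\phi|^2$ have bounded mass and concentrate on $\partial Z$, where $\underline u\le u$. Therefore
\[
\int(\underline E-E)(t_0)\phi_0\le\iint(\underline E-E)(g-g_j)\Delta\phi=O(j^{-1/2}).\qedhere
\]
\end{proof}

The next proposition reduces the thickness of the front by a fixed factor.

\begin{proposition}\label{proposition:harnack}
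There are $d_0,\theta_0,c_0\in(0,\frac12)$ with the following property. Suppose that $0\in\Gamma$, that the solution is $d$-flat in $\cC_1$ with respect to an exact profile, and that
\begin{equation}\label{eq:small}
d\le d_0,\qquad|m'|\le m\le d^2,\qquad a\le\frac m8,\qquad\int_{I_1}|a-\beta m|\le d_0 .
\end{equation}
Then, after a constant is added to $b$, the solution is $(1-c_0)d$-flat in $\cC_{\theta_0}$.
\end{proposition}

\begin{proof}
Take $\nu=e_n$, and note that $|b(0)|\le d$ and $|b'|\le m/8$. We shall choose a large $N$, put $\ell=1/(18N)$, then choose a small $\sigma\le1/N$, and finally $\theta_0$ and $d_0$. The constants $C$, $c_1$ and $r_1$ do not depend on these choices.

\emph{Step 1: a smaller scale.} For $t\in I_{1/2}$, apply Lemma \ref{lemma:lin}(i) in the cylinder of radius $\frac12$ centred at $(b(t)e_n,t)$, with $A_\pm=\alpha_\pm(t)$, width $d+d^2$ and $\delta=Cdm(t)$. Then rescale by $\sigma$, keeping the same notation, and put $\bar d=(d+d^2)/\sigma$. We may assume that $\bar d\le\sigma$. Let $Z=(-1,1)^n$ and $I_\ell=(t_*,0]$. In $\overline Z\times[t_*,0]$ the front lies within $\bar d$ of $\{y=0\}$, and
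\begin{gather}
|b|\le\tfrac14,\qquad m\le\bar d^2,\qquad|m'|\le\sigma m,\qquad|\alpha_\pm'|\le\sigma\bar dm,\label{eq:slow}\\
u\ge(\alpha_+-L)^+(y-\bar d)^+-(\alpha_-+L)(y-\bar d)^-,\qquad L=C\sigma\bar dm.\label{eq:lower}
\end{gather}
The symmetric upper bound also holds.

\emph{Step 2: an alternative.} Let $\vartheta:\R\to[0,1]$ be continuous, with $\vartheta=0$ on $(-\infty,-1]$ and $\vartheta(p)+\vartheta(-p)=1$. Let $\xi(x',t)\in[0,1]$ be continuous, equal to $0$ if $|x'|\ge\frac12$ or $t=t_*$, and equal to $1$ if $|x'|\le\frac14$ and $t\ge t_*+1$. Let $\Psi$ solve $c_\pm\partial_t\Psi=\Delta\Psi$ in $(Z\times I_\ell)\cap\{\pm y>0\}$, with data
\[
\xi\,\vartheta\Big(\frac{u-P}{\sigma\bar dm}\Big)\quad\text{on }\{|x_n|=1\},
\]
and zero data on the remaining parabolic boundary, including $\{y=0\}$. Define $\Psi^*$ in the same way with $P-u$ in place of $u-P$. Both functions take values in $[0,1]$. By odd reflection in the lateral faces and Schauder estimates, their first and second space derivatives are bounded by $C$ in $\{|x_n|\le\frac78\}$, on each side of $\{y=0\}$.

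The sum $\Psi+\Psi^*$ has data $\xi$. By Hopf's lemma, its two inner normal derivatives at $(b(t)e_n,t)$ are at least $c_1>0$ for $t\ge t_*+2$. Let $\omega_\pm(t)\in[0,C]$ be the minimum, over $|x'|\le r_1$, of the inner normal derivative of $\Psi$ on $\{y=0\}$ from the side $\pm y>0$. Define $\omega_\pm^*$ likewise. For a small $r_1$ we have $\omega_\pm+\omega_\pm^*\ge c_1/2$ when $t\ge t_*+2$. Put
\[
z(t)=\int_{t_*}^t(\alpha_+\omega_++\alpha_-\omega_-),
\]
and define $z^*$ likewise. At the time when $s=-\ell/2$,
\[
z+z^*\ge\tfrac12c_1\big(\beta(\ell/2-2\bar d^2)-d_0/\sigma\big)\ge2c_2,\qquad c_2=c_1\beta\ell/16 .
\]
Reversing the phases and the direction of $x_n$ exchanges $z$ and $z^*$. So we may assume that $z\ge c_2$ on $I_{\ell/2}$. Note also that $0\le z'\le Cm$ and $z\le C/N$.

\emph{Step 3: a subsolution.} Fix smooth cut-off functions with values in $[0,1]$: $\psi(x')$ is supported in $B'_{r_1}$ and equals $1$ in $B'_{r_1/2}$, while $\varsigma(x_n)$ is supported in $[-\frac34,\frac34]$ and equals $1$ in $[-\frac12,\frac12]$. Define
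\[
M=N\bar d(z+\sigma)m,\qquad f=\bar d(1-z\psi)+9\int_{t_*}^tM,\qquad Y=y-f,
\]
and $\tilde\Psi(x,t)=\Psi(x',x_n-\varsigma f,t)$. Since $z$ is nondecreasing and $9N\ell=\frac12$,
\begin{equation}\label{eq:f}
\bar d(1-z\psi)\le f\le\bar d\big(1-z\psi+\tfrac12(z+\sigma)\big).
\end{equation}
Moreover $|\nabla f|+|D^2f|\le C\bar dz$, $M+|\partial_tf|\le C\bar dm$, $|M'|\le C\sigma M$ and $0\le\tilde\Psi\le C|Y|$. On $\{\pm Y>0\}$ let
\[
U_\pm=\alpha_\pm Y-M(4|Y|-Y^2)+\bar d\alpha_\pm\tilde\Psi .
\]
As $|Y|\le2$, we have $4|Y|-Y^2\ge2|Y|$, and $U_-\le0$. Set $\underline u=\max\{U_+,0\}$ on $\{Y>0\}$, $\underline u=U_-$ on $\{Y\le0\}$, and $\underline\chi=\one_{\{Y>0\}}$.

Apply $\Delta-c_\pm\partial_t$ to the three terms of $U_\pm$ and use \eqref{eq:slow}. The results are bounded below by $-C\bar d(z+\sigma)m$, by $M$, and by $-C\sigma\bar dm$, respectively. So $U_\pm$ are subsolutions if $N$ is large. On $\{Y=0\}$, the jump of $\partial_n\underline u$ is at least $\alpha_+-\alpha_--8M+\bar d\psi z'$. Since the profile is exact,
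\[
\partial_tY=\alpha_+-\alpha_-+\bar d\psi z'-9M\le(\alpha_+-\alpha_--8M+\bar d\psi z')(1+|\nabla f|^2),
\]
where we used $Cm|\nabla f|^2\le M$. These two facts say that $\partial_t\underline E\le\Delta\underline u$.

It remains to compare on the parabolic boundary. On the lateral faces and at $t=t_*$, we have $\tilde\Psi=0$, $Y\le y-\bar d$ and $2M\ge L$. So $\underline u\le u$ there by \eqref{eq:lower}. Clearly $\underline\chi(t_*)\le\chi(t_*)$. On $\{x_n=\pm1\}$,
\[
U_\pm\le\alpha_\pm(y-\bar d)+\bar dzm-M+\bar d\alpha_\pm\Psi .
\]
Where $\Psi=0$, this is at most $u$ by \eqref{eq:lower}. Where $\Psi>0$, it is at most $u$ because $u\ge\alpha_\pm y-\sigma\bar dm$ there. Also $u\ge0$ on $\{x_n=1\}$. Lemma \ref{lemma:comp} and Remark \ref{remark:pure} now give $\{Y>0\}\subset\cL$ in $Z\times I_\ell$.

\emph{Step 4: conclusion.} Take $\sigma\le c_2/2$. By \eqref{eq:f}, $f\le(1-c_2/4)\bar d$ for $|x'|\le r_1/2$ and $t\in I_{\ell/2}$. Return to the original scale, and put $c_0=c_2/16$. We have found $r_2>0$, independent of $d$, and $|h|\le d$, such that the front lies within $(1-c_0)d$ of $\{y=h\}$ in $\cC_{r_2}$. Replace $b$ by $b+h$, and apply Lemma \ref{lemma:lin}(i) with radius $r_2/2$, width $d$ and $\delta=Cdm$. In $\cC_{\theta_0}$ it gives
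\[
|u-P|\le ad+Cdm(\theta_0+d)/r_2\le\tfrac12dm,
\]
if $\theta_0$ and $d_0$ are small. The bound on $\alpha_\pm'$ is inherited.
\end{proof}

We can now improve the flatness by linearisation.

\begin{proposition}\label{proposition:improve}
There are $\e_0,\theta\in(0,\frac14]$ and $C_0$ with the following property. Suppose that $0\in\Gamma$, that the solution is $\e$-flat in $\cC_1$ with $|b|\le\frac14$, and that \eqref{eq:small} holds with $\e,\e_0$ in place of $d,d_0$. Then
\begin{equation}\label{eq:b}
\Big|b(t)-\int_t^0(\alpha_+-\alpha_-)\Big|\le C_0\e\quad\text{on }I_1,
\end{equation}
and the solution is $\frac12\theta\e$-flat in $\cC_\theta$ with respect to a profile satisfying
\[
|\tilde\nu-\nu|\le C_0\e,\qquad|\tilde\alpha_\pm-\alpha_\pm|\le C_0\e m,\qquad|\tilde b|\le\theta/4 .
\]
\end{proposition}

\begin{proof}
Take $\nu=e_n$. Test \eqref{eq:int2} with $\phi=\zeta(x')\varsigma(x_n)$, where $\varsigma$ is as above, $\zeta\in C_c^\infty(B'_{1/4})$ and $\int\zeta=1$. We have
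\[
\int u\Delta\phi\,dx=\alpha_+-\alpha_-+O(\e m),\qquad\int E\phi\,dx=\text{const}-b+O(\e).
\]
Since $|b(0)|\le\e$, \eqref{eq:b} follows. We replace $b$ by $\int_t^0(\alpha_+-\alpha_-)$. The profile is now exact, and the solution is $C\e$-flat.

The constants $\theta$ and $C_0$ will be fixed in Step 4, independently of the solution. It suffices to consider a sequence of solutions for which $\e_0\to0$, and to prove the conclusion along a subsequence. We omit the index, and use $s$ as the time variable.

\emph{Step 1: convergence of the front.} Apply Proposition \ref{proposition:harnack} repeatedly at a point of $\Gamma\cap\cC_{1/2}$, starting from the radius $\frac12$. For each fixed $k$, the rescaled form of \eqref{eq:small} holds in the first $k$ steps once $\e_0$ is small. So the oscillation of $y/\e$ on $\Gamma$, in the cylinder of radius $\frac12\theta_0^k$ about this point, is at most $C(1-c_0)^k$. Each segment $\{|y|\le\frac14\}$ with $x'$ and $s$ fixed meets $\Gamma$. By the Arzel\`a--Ascoli argument, there is a continuous function $\vp$ on $\overline{B'_{1/4}}\times[-\frac14,0]$, with $|\vp|\le C$ and $\vp(0,0)=0$, such that along a subsequence
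\begin{equation}\label{eq:conv}
\text{the front lies with}\text{in $o(\e)$ of }\{y=\e\vp(x',s)\}.
\end{equation}

\emph{Step 2: the limit equation.} We may assume that $(u-P)/(\e m)$, as a function of $(x',y,s)$, converges weakly$^*$ to some $w$ with $|w|\le C$. We may also assume that $\alpha_\pm/m$ converge weakly$^*$ to functions $A_\pm(s)$. Then $A_++A_-=\beta$. Since $\partial_t(E-\one_{\{y>0\}})=\Delta(u-P)$, each test function $\zeta(x',y,s)$ satisfies
\[
-\iint\frac{E-\one_{\{y>0\}}}\e\Big(\partial_s\zeta-\frac{b'}m\partial_y\zeta\Big)dx\,ds=\iint\frac{u-P}{\e m}\Delta\zeta\,dx\,ds .
\]
Let $\zeta$ be even in $y$. By \eqref{eq:conv} and $|u|\le C\e^2$, the left side tends to $\iint\vp\,\partial_s\zeta|_{y=0}\,dx'ds$. Hence $\bar w=w(x',y,s)+w(x',-y,s)$ satisfies
\begin{equation}\label{eq:limit}
\Delta\bar w=-2\partial_s\vp\,\delta_{\{y=0\}} .
\end{equation}

To find the trace of $\bar w$, fix a small $\eta$, and let $\varpi$ be a modulus of continuity of $\vp$. Apply Lemma \ref{lemma:lin}(i) in cylinders of radius $\eta$ centred on $\{y=\e\vp\}$, with $d=\e(\varpi(\eta)+o(1))$ and $\delta=C\e m$. In the limit,
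\[
|w+A_\pm\vp|\le\varpi(\eta)+C|y|/\eta\quad\text{a.e.\ in }\{|x'|<\tfrac18,\ 0<\pm y<\tfrac\eta2\}.
\]
So for a.e.\ $s$, $\bar w$ is continuous across $\{y=0\}$ and equals $-\beta\vp$ there.

Let $\psi=\zeta_0\vp$, where $\zeta_0\in C_c^\infty(B'_{1/4})$ equals $1$ in $B'_{1/8}$. Let $p_h$ be the Poisson kernel on $\R^{n-1}$ and $\Lambda=(-\Delta_{x'})^{1/2}$. The function $\bar w+\beta p_y*\psi$ is bounded and harmonic for $y>0$, and it vanishes on $B'_{1/8}\times\{0\}$. By odd reflection and \eqref{eq:limit},
\begin{equation}\label{eq:half}
\partial_s\psi+\beta\Lambda\psi=F\quad\text{in }B'_{1/16}\times(-\tfrac14,0),\qquad|D^k_{x'}F|\le C_k\text{ for all }k .
\end{equation}

\emph{Step 3: regularity of the limit.} Let $\zeta_1\in C_c^\infty(B'_{1/16})$ equal $1$ in $B'_{1/32}$. Write Duhamel's formula for $\psi$ from the time $-\frac15$, with source $\zeta_1F+(1-\zeta_1)(\partial_s+\beta\Lambda)\psi$. For $s>-\frac18$, the contributions of the initial value and of $\zeta_1F$ have bounded $x'$-derivatives of all orders. For $|x'|\le\frac1{64}$, the kernel $(1-\zeta_1(v))p_{\beta h}(x'-v)$ is smooth up to $h=0$, with all derivatives $O((1+|v|)^{-n})$. Moving $\partial_s+\beta\Lambda$ onto this kernel, we get the same bounds for the last contribution. By \eqref{eq:half}, $\partial_s\vp$ and $\partial_s\nabla\vp$ are then bounded near the origin. Thus there is $q\in\R^{n-1}$ with $|q|\le C$ such that, for small $r$,
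\begin{equation}\label{eq:taylor}
|\vp(x',s)-\vp(0,s)-q\cdot x'|\le Cr^2,\qquad|\partial_s\vp|\le C\qquad(|x'|\le r,\ -r\le s\le0).
\end{equation}

\emph{Step 4: the new profile.} Let $\tilde\nu$ be the unit vector parallel to $(-\e q,1)$, let $\tilde b=b+\e\vp(0,s)$, and let $\tilde y=x\cdot\tilde\nu-\tilde b$. Fix a small $\theta$, and go far enough along the sequence. Then $|\tilde b|\le\theta/4$ on $I_\theta$.

For $t\in I_{2\theta}$, consider the cylinder $Q_r$ centred at $(\tilde b(t)\tilde\nu,t)$, where $\theta\le r\le\theta^{1/3}$. By \eqref{eq:conv} and \eqref{eq:taylor}, the front lies within $C\e r^2$ of $\{\tilde y=0\}$ in it, and $\tilde b$ varies by $O(\e^2)$. Let $\e m(t)e(r)$ be the error, in this cylinder, of an approximation of $u$ by $A_+\tilde y^+-A_-\tilde y^-$ with constants $A_\pm\ge0$. The choice $A_\pm=\alpha_\pm(t)$ gives $e(\theta^{1/3})\le C$. Lemma \ref{lemma:lin}(ii) produces new constants with $e(\rho)\le C(r^2+e(r)\rho^2/r^2)$. Using it twice, we obtain
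\[
e(\theta^{2/3})\le C\theta^{2/3},\qquad e(2\theta)\le C\theta^{4/3},
\]
and the constants have changed by at most $C(\theta)\e m$. By Remark \ref{remark:interp}, there are $\tilde\alpha_\pm$ for which the solution is $C\theta^{4/3}\e$-flat in $\cC_\theta$. We fix $\theta$ so that $C\theta^{1/3}\le\frac12$.
\end{proof}

As in \cite{Kim}, we finish by iterating to a pointwise expansion at each free boundary point, and applying Whitney's extension theorem.

\begin{proof}[Proof of Theorem \ref{theorem:reg}]
Translate a point $z\in\Gamma\cap O$ to the origin, and let $r_k=\theta^k$. We claim that the solution is $2^{-k}\e_1r_k$-flat in $\cC_{r_k}$, with respect to profiles $(\nu^k,b^k,\alpha^k_\pm)$ given by Proposition \ref{proposition:improve}. Indeed, at the $k$-th step $|\alpha_\pm^k-\alpha_\pm|\le2C_0\e_1m$. So \eqref{eq:adm} yields
\[
a^k\le\frac m8,\qquad\int_{I_{r_k}}|a^k-\beta m|\le C\e_1r_k,\qquad r_km\le(2^{-k}\e_1)^2,
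\]
and the proposition applies again after rescaling by $r_k$.

From now on $z$ ranges over a small neighbourhood of a fixed $z_0$ in $\Gamma\cap O$, and constants may depend on the minimum of $m$ there. Then $I_r$ has length comparable to $r$. Define $\gamma$ by $\theta^{2\gamma}=\frac12$. The sequences $\nu^k$ and $\alpha^k_\pm(0)$ converge at the rate $r_k^{2\gamma}$ to limits $\nu(z)$ and $A_\pm(z)$. If $\e_1$ is small, then $\nu(z)\cdot e_n\ge\frac12$, and $A_++A_->0$ because $a(0)\ge(\beta-\e_1)m(0)$. For $t\in I_{r_k}$, a comparison with the profile of index $i=\lfloor k/2\rfloor$ gives
\[
|\alpha_\pm^k(t)-A_\pm|\le C\big(r_i^{2\gamma}+r_i^{2\gamma-2}r_k\big)\le Cr_k^\gamma .
\]
Let $l_z=\nu(z)\cdot x+(A_+-A_-)t$. By \eqref{eq:b}, in $B_r\times(-r,0]$ the front lies within $Cr^{1+\gamma}$ of $\{l_z=0\}$, and
\begin{equation}\label{eq:expansion}
|u-(A_+l_z^+-A_-l_z^-)|\le Cr^{1+\gamma}.
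\end{equation}

Now undo the translation. If $z$ and $z'$ are at Euclidean distance $r$, their cylinders of size $4r$ contain a common cylinder of size $r$. Comparing the two expansions there, we see that $\nu$ and $A_\pm$ are $C^\gamma$ on $\Gamma$, and that $|l_z(z')|\le C|z-z'|^{1+\gamma}$. By Whitney's theorem and the implicit function theorem, $\Gamma$ is contained near $z_0$ in a $C^{1,\gamma}$-graph. Each side of this graph is connected and misses $\Gamma$. By the expansion at $z_0$, the upper side lies in $\cL$ and the lower side in $\cS$. So $\Gamma$ is the whole graph, and its normal speed is $A_+-A_-$. Finally, \eqref{eq:expansion} and the interior gradient estimate give $\nabla u=A_\pm(z)\nu(z)+O(r^\gamma)$ at the points $z\pm(re_n,0)$. Hence $z_0\in\cR$.
\end{proof}

\section{Flat Free Boundaries}\label{section:flat}

We next deduce a statement whose flatness hypothesis concerns only the phases, and not the temperature.

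\begin{theorem}\label{theorem:flat}
For each $\eta>0$ there is $\e>0$, depending only on $n$, $c_\pm$ and $\eta$, with the following property. Let $J=[t_1,t_2]$, and suppose that $|u|\le\e$ in $B_1\times J$. Suppose also that for each $t\in J$ there is $b(t)\in[-\frac18,\frac18]$ such that
\begin{equation}\label{eq:flat}
\chi(t)=\one_{\{x_n>b(t)\}}\quad\text{a.e.\ in }B_1\cap\{|x_n-b(t)|>\e\}.
\end{equation}
Then
\[
\mu\big(\Sigma\cap(B_{1/4}\times J)\big)\le\eta K,\qquad\text{where }K=1+\iint_{B_1\times J}|u| .
\]
\end{theorem}

\begin{proof}
Let $\rho$ be small and $\e\le\rho^2$. We may assume that $u\not\equiv0$ in $B_{3/4}\times J$. Define
\[
m_0(t)=\sup_{t'\in J}e^{-|t-t'|}\sup_{B_{3/4}}|u(t')| .
\]
Then $|m_0'|\le m_0\le\e$. The local maximum estimate for $u^\pm$ on time intervals of unit length gives $\int_Jm_0\le CK$. By \eqref{eq:mass}, $\mu(B_{1/2}\times J')\le C\e$ for intervals $J'\subset J$ of length at most $5$. We may therefore assume $|J|\ge5$ and work in $J_0=[t_1+2,t_2-2]$. Moreover, by \eqref{eq:flux}, $b$ oscillates by at most $C\e$ on each such $J'$. So the front lies within $C\e$ of $\{x_n=b(t)\}$.

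\emph{Step 1: a profile in a column.} Fix $z'\in B'_{1/4}$, and let $Z=\{|x'-z'|<\rho,\ |x_n|<\frac14\}$. Apply Lemma \ref{lemma:lin}(ii) in the cylinders of radius $\frac14$ centred at $(z',b(t),t)$, with $A_\pm=0$ and $\delta=Cm_0(t)$. By Remark \ref{remark:interp}, we obtain a profile $(e_n,b,\alpha_\pm)$ on $J_0$ such that
\begin{equation}\label{eq:column}
a\le Cm_0,\qquad|u-P|+\rho^3|\alpha_\pm'|\le C\rho^2m_0\quad\text{for }|x-(z',b(t))|\le4\rho .
\end{equation}
Since $\mu$ is supported on $\Gamma$, \eqref{eq:mass} and \eqref{eq:column} give
\begin{equation}\label{eq:colmass}
\mu(Z\times J')\le C\rho^{n+1}\min_{J'}(a+\rho m_0)\quad\text{for intervals }J'\subset J_0,\ |J'|\le\rho^2 .
\end{equation}
Summing over such intervals and using \eqref{eq:flux}, we find a universal $C_*$ with
\begin{equation}\label{eq:speed}
|b(t_0)-b(t)|\le C_*\int_t^{t_0}(a+\rho m_0)+C\e\qquad(t<t_0).
\end{equation}
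We now fix $\beta=\min\{\frac1{16},\frac1{8C_*}\}$, assume $\rho^{1/2}\le\beta$, and define the weight
\[
m=\beta^{-1}a+\rho^{1/2}m_0 .
\]
Then $a+\rho m_0\le\beta m$ and $\rho^2|m'|\le m\le C\e$, if $\rho$ is small.

\emph{Step 2: good times.} Call an interior point $t_0$ of $J_0$ good if
\[
\int_{\min J_0}^{t_0}m>\rho\qquad\text{and}\qquad\sup_{t\in J_0,\ t<t_0}\frac{\int_t^{t_0}\rho^{1/2}m_0}{\int_t^{t_0}m}<\e_1 .
\]
Since $m$ and $m_0$ are continuous and positive, the good times form an open set $G$. Translate a point of $\Gamma\cap(Z\times G)$ to the origin, and rescale by $\rho$. By \eqref{eq:column}, the solution becomes $C\rho^{1/2}$-flat in $\cC_1$. Condition \eqref{eq:adm} holds by \eqref{eq:speed} and the definitions of $m$ and $G$. For small $\rho$, Theorem \ref{theorem:reg} shows that $\Sigma$ does not meet $Z\times G$.

\emph{Step 3: the remaining times.} Divide $J_0$ into intervals $J'$ with $\rho^2/2\le|J'|\le\rho^2$. On each of them, $m$ and $m_0$ are constant up to a universal factor. The intervals that contain a time violating the first condition have total $m\,dt$-measure at most $2\rho$. On an interval that contains a time violating the second, the uncentred maximal function of $\rho^{1/2}m_0/m$, with respect to $m\,dt$, exceeds $c\e_1$. By the weak type $(1,1)$ inequality, these intervals have total measure at most $C\rho^{1/2}K$. Now \eqref{eq:colmass} gives
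\[
\mu\big(\Sigma\cap(Z\times J_0)\big)\le C\rho^{n-1}\rho^{1/2}K .
\]
Since $C\rho^{1-n}$ columns cover $B_{1/4}$, the theorem follows by taking $\rho$ small.
\end{proof}

\section{Measure Estimate of Singular Set}\label{section:sing}

We now come to the main result.

\begin{theorem}\label{theorem:main}
Let $(u,\chi)$ be a solution to \eqref{eq:main} in $\Omega\times[0,T)$ that satisfies \eqref{eq:H}.
\begin{enumerate}[(i)]
\item For a.e.\ $x\in\Omega$, the line $\{x\}\times(0,T)$ meets $\Gamma$ only at regular points. It does so transversally, and finitely many times before each $T'<T$. In particular, $|\pi(\Sigma)|=0$.
\item $\mu_+(\Sigma)=\mu_-(\Sigma)=0$.
\end{enumerate}
\end{theorem}

\begin{corollary}
In the setting of Theorem \ref{theorem:main}, $\mu_\pm=|\nabla u^\pm|\,\mathcal H^{n-1}|_{\cR_t}\,dt$, where $\cR_t$ is the slice of $\cR$ at time $t$. Each point of $\Gamma$ is a limit of regular points, unless $u$ vanishes identically in a backward neighbourhood of it.
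\end{corollary}

\begin{proof}
The formula holds near $\cR$ by an integration by parts, and hence everywhere by (ii). Near a point of $\Gamma\setminus\overline\cR$, $u^\pm$ are then nonnegative solutions of heat equations that vanish at this point. The strong maximum principle applies.
\end{proof}

\begin{remark}
Under \eqref{eq:H} alone, (i) cannot be improved to a bound on the Hausdorff dimension. Indeed, $u=0$, $\chi=\one_{D_0}$ is a solution, and the null set $\partial D_0$ may have dimension $n$. The solution $u=0$, $\chi=\frac12$ shows that \eqref{eq:H} cannot be dropped from (i).
\end{remark}

We use two results of Caffarelli \cite{C77,C98} on the obstacle problem; see also \cite[Chapters 3 and 5]{PSU}. Let $k>0$, and let $W\ge0$ be a solution of $\Delta W=k\one_{\{W>0\}}$ in $\R^n$ that has a zero.
\begin{enumerate}[(O1)]
\item $W$ is convex.
\item If $\{W=0\}$ has positive density at one of its boundary points $x_*$, then $\rho^{-2}W(x_*+\rho x)\to\frac k2((x\cdot\nu)^+)^2$ locally uniformly along a sequence $\rho\to0$, for some unit vector $\nu$.
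\end{enumerate}
We also need a compactness lemma.

\begin{lemma}\label{lemma:compact}
Let $W_j\ge0$ be continuous on a closed ball $\overline B$, with $\Delta W_j$ bounded in total variation on $B$. Then a subsequence either converges in $L^1_{loc}(B)$, or tends to $\infty$ in measure.
\end{lemma}

\begin{proof}
Write $W_j$ as the sum of a nonnegative harmonic function and a Green potential. The potentials are precompact in $L^1(B)$, and Harnack's inequality applies to the harmonic parts.
\end{proof}

We first freeze the ratio of the fluxes at points where melting takes place.

\begin{proposition}\label{proposition:melt}
In the setting of Corollary \ref{corollary:tau}, $(x,\tau(x))\in\cR$ for a.e.\ $x\in D$ with $\tau(x)<T$.
\end{proposition}

\begin{proof}
Otherwise, for some $T'<T$ the set $X=\{x\in D:\tau(x)<T',\ (x,\tau(x))\in\Sigma\}$ has positive measure. We work in $D\times(t_1,T')$.

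\emph{Step 1: freezing.} Let $\lambda$ be the image of Lebesgue measure on $\{\tau<T'\}$ under $x\mapsto(x,\tau(x))$. By Corollary \ref{corollary:tau}, $\lambda$ is the restriction of $\partial_t\chi$ to the graph of $\tau$. Write
\[
\mu_\pm=k_\pm(x)\lambda+\mu_\pm',\qquad\mu_\pm'\perp\lambda .
\]
Then $k_+-k_-=1$ by \eqref{eq:flux}. Disintegrate $\mu'=\mu_+'+\mu_-'$ as $\int\mu'_x\,dx+\mu''$, where $\pi_*\mu''$ is singular. For a.e.\ $x$ we have $\mu_x'(\{\tau(x)\})=0$, and
\[
\mu'(B_r(x)\times J)/|B_r|\to\mu'_x(J)\quad\text{as }r\to0
\]
for all intervals $J$ with rational endpoints. Choose such a point $x_0\in X$ which is also a density point of $X$, a Lebesgue point of $k_\pm$, and a point of approximate continuity of $\tau$, and at which Corollary \ref{corollary:tau} holds. From now on $k_\pm$ denote the constants $k_\pm(x_0)$.

Take rational intervals that shrink to $\tau(x_0)$ and contain it in their interior. For the $j$-th interval, rescale about $(x_0,\tau(x_0))$ by a sufficiently small radius. We obtain solutions $(u_j,\chi_j)$ and intervals $J_j=[q_j,q_j']$ such that, for every $R$, as $j\to\infty$:
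\begin{enumerate}[(1)]
\item $\sup_{B_R\times J_j}|u_j|\to0$, and $\chi_j(q_j)=0$ in $B_R$ for large $j$;
\item $\tau_j(x)\in J_j$ and $(x,\tau_j(x))\in\Sigma_j$, for all $x\in B_R$ outside a set of measure $o(1)$;
\item $\mu_{\pm,j}-k_\pm\lambda_j\to0$, and hence $\partial_t\chi_j-\lambda_j\to0$, in total variation on $B_R\times J_j$.
\end{enumerate}
In particular $\chi_j(t)-\one_{\{\tau_j<t\}}\to0$ in $L^1(B_R)$, uniformly for $t\in J_j$.

\emph{Step 2: the obstacle problem.} Let $W_j(t)=\int_{q_j}^tu_j^+$. This function vanishes on $\{\tau_j\ge t\}$. By \eqref{eq:int} and (3), $\Delta W_j(t)-k_+\chi_j(t)\to0$ locally in total variation, uniformly in $t$. Choose $t_j\in J_j$ with $\fint_{B_1}\chi_j(t_j)=\frac12$. By Lemma \ref{lemma:compact}, along a subsequence $W_j(t_j)\to W$ in $L^1_{loc}(\R^n)$ and $\chi_j(t_j)\to g$ weakly$^*$. Here $\Delta W=k_+g$ and $W(1-g)=0$. As $W\in W^{2,p}_{loc}$, we have $\Delta W=0$ a.e.\ on $\{W=0\}$. Therefore $g=\one_{\{W>0\}}$, and $\chi_j(t_j)\to g$ in $L^1_{loc}$.

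By (O1), $\{W=0\}$ is a convex set that fills half of $B_1$, so (O2) applies at its boundary points. Properties (1)--(3) are unchanged by a fixed rigid motion and rescaling. By a diagonal argument we may thus assume that $W=\frac12k_+(x_n^+)^2$.

Now take any times $\tilde t_j\in[q_j,t_j]$. By the same reasoning, any subsequential limit of $W_j(\tilde t_j)$ solves the obstacle problem. It is convex and lies below $W$, so it depends on $x_n$ only. Hence, along a subsequence and for some $b\in[0,\infty]$,
\begin{equation}\label{eq:planes}
W_j(\tilde t_j)\to\tfrac12k_+((x_n-b)^+)^2,\qquad\chi_j(\tilde t_j)\to\one_{\{x_n>b\}}\qquad\text{in }L^1_{loc}.
\end{equation}
Suppose that $b<\infty$, and let $V_j=\int_{\tilde t_j}^{t_j}u_j^-$. By (3), the negative part of $\partial_t\chi_j$ tends to $0$. So $V_j$ vanishes on $B_R\cap\{x_n>b\}$ outside a set of measure $o(1)$. By \eqref{eq:int}, (3) and Lemma \ref{lemma:compact},
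\begin{equation}\label{eq:cold}
V_j\text{ is bounded in }L^1_{loc}(\R^n),\qquad V_j\to0\text{ in }L^1_{loc}(\{x_n>b\}).
\end{equation}

\emph{Step 3: flatness.} Define a continuous function $b_j(t)\in[-1,1]$ by $\int_{B_1}\chi_j(t)=|B_1\cap\{x_n>b_j(t)\}|$. Then $b_j(q_j)=1$ and $b_j(t_j)\to0$. Let $t_j'$ be the last time before $t_j$ at which $b_j=\frac1{10}$. By \eqref{eq:planes}, $-o(1)\le b_j\le\frac1{10}$ on $[t_j',t_j]$. We claim that for each $\e\in(0,1)$ and all large $j$, \eqref{eq:flat} holds on $[t_j',t_j]$ with $b=b_j$.

It suffices to check this along times $\tilde t_j\in[t_j',t_j]$ that satisfy \eqref{eq:planes}. Cover $\overline{B_1}\cap\{|x_n-b|\ge\e/2\}$ by finitely many balls $B$ with $2B\Subset\{|x_n-b|>\e/4\}$. If $B$ lies below the plane, then $W_j(\tilde t_j)\to0$ in $L^1(2B)$. By (1) and Theorem \ref{theorem:pure}(a), $\chi_j(\tilde t_j)=0$ in $B$ for large $j$.

If $B$ lies above the plane, choose $t_j^*<\tilde t_j$ with $b_j(t_j^*)=b+\e/8$. By \eqref{eq:planes} and \eqref{eq:cold}, $\chi_j(t_j^*)\to1$ and $\int_{t_j^*}^{\tilde t_j}u_j^-\to0$ in $L^1(2B)$, and
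\[
\int_{t_j^*}^{\tilde t_j}u_j\,dt\to\tfrac12k_+\big((x_n-b)^2-(x_n-b-\e/8)^2\big)>0\quad\text{in }\overline{2B}.
\]
The last convergence is uniform, since the Laplacians are bounded by \eqref{eq:int2}. Theorem \ref{theorem:pure}(b) gives $\chi_j(\tilde t_j)=1$ in $B$ for large $j$. The claim is proved.

By \eqref{eq:planes} and \eqref{eq:cold}, the integrals of $|u_j|$ over $B_1\times[t_j',t_j]$ are bounded. So Theorem \ref{theorem:flat} gives $\mu_j(\Sigma_j\cap(B_{1/4}\times[t_j',t_j]))\to0$. But $\mu_j\ge\lambda_j$, and by (2) and \eqref{eq:planes} the $\lambda_j$-measure of this set tends to $|B_{1/4}\cap\{0<x_n<\frac1{10}\}|>0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}(i)]
Discard the exceptional sets of Corollary \ref{corollary:tau} and Proposition \ref{proposition:melt}, for all rational balls $D$, all rational $t_1\ge0$, and both orders of the phases. Discard also $\partial D_0$, and the critical values of $\pi:\cR\to\R^n$, which form a null set by Sard's theorem.

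Over any remaining $x$, the line starts in $\cL$ or in $\cS$, by \eqref{eq:H}. It stays in this phase until $T$, or until it crosses $\cR$ transversally. After a crossing it is in the other phase at some rational time, and the argument repeats. Each crossing adds $1$ to the variation of $\chi(x,\cdot)$, which is finite on $(0,T')$ for a.e.\ $x$.
\end{proof}

By (i), $|\partial_t\chi|(\Sigma)=0$, so the ratio of the fluxes equals $1$ a.e.\ on $\Sigma$. It remains to freeze it there.

\begin{proof}[Proof of Theorem \ref{theorem:main}(ii)]
Suppose that $\mu(\Sigma)>0$.

\emph{Step 1: choice of cylinders.} Fix $j\ge1$. By differentiation of measures, there is a cube $D\times J$ on which $|u|\le1/j$ and
\[
\mu((D\times J)\setminus\Sigma)<j^{-1}\mu((D\times J)\cap\Sigma).
\]
Let $\lambda'$ and $\lambda$ be the projections to $D$ of these two parts of $\mu$, in this order. By (i), $\lambda$ is singular, whereas $\pi_*|\partial_t\chi|$ is absolutely continuous. So there is a point, which we take as the origin, such that for all small $r$,
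\[
\lambda'(B_r)\le j^{-1}\lambda(B_r),\qquad|\partial_t\chi|(B_r\times J)\le j^{-1}\lambda(B_r),\qquad\lambda(B_{r/4})\ge r^n .
\]
The last inequality implies that $\lambda(B_r)\le4^{n+1}\lambda(B_{r/4})$ for some such $r$.

Divide $J$ into $N$ intervals $J'$ with $r^n\le\mu(B_{r/4}\times J')\le2r^n$. The sum over these intervals of
\[
\mu(B_r\times J')+j\mu((B_r\times J')\setminus\Sigma)+j|\partial_t\chi|(B_r\times J')
\]
is at most $4\lambda(B_r)\le CNr^n$. So one term is at most $Cr^n$. Rescaling by $r$, we obtain solutions on $B_1\times J_j$, with $J_j=[q_j,q_j']$, such that $|u_j|\le1/j$ and
\begin{equation}\label{eq:cells}
\begin{gathered}
1\le\mu_j(B_{1/4}\times J_j)\le\mu_j(B_1\times J_j)\le C,\\
\mu_j((B_1\times J_j)\setminus\Sigma_j)+|\partial_t\chi_j|(B_1\times J_j)\le C/j .
\end{gathered}
\end{equation}

\emph{Step 2: a harmonic limit.} Let $W_{\pm,j}=\int_{J_j}u_j^\pm$. Where both functions are positive, $\chi_j(x,\cdot)$ has variation at least $1$. So this happens only on a set of measure at most $C/j$.

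Apply Lemma \ref{lemma:compact} to both sequences. If $W_{+,j}\to\infty$ in measure, then $W_{-,j}\to0$ in $L^1_{loc}(B_1)$. By \eqref{eq:mass} and \eqref{eq:flux}, this gives $\mu_j(B_{1/4}\times J_j)\to0$, which is false. The same holds with the signs reversed. So along a subsequence, both sequences converge in $L^1_{loc}(B_1)$, and the product of the limits is zero. By \eqref{eq:int2}, the limits are the positive and negative parts of a harmonic function $W$. By \eqref{eq:int}, $\pi_*\mu_j\to\Delta|W|$ weakly, and so $\Delta|W|\neq0$. Also, by \eqref{eq:cells}, $\chi_j(t)\to\one_{\{W>0\}}$ in $L^1(B_1)$, uniformly for $t\in J_j$.

Since $\Delta|W|=2|\nabla W|\mathcal H^{n-1}|_{\{W=0\}}$, there is a zero $x_*$ of $W$ with $\nabla W(x_*)\ne0$. By Taylor expansion, there is $\eta>0$, depending only on $n$, such that for all small $\rho$,
\begin{equation}\label{eq:big}
\Delta|W|(B_{\rho/4}(x_*))\ge4\eta\Big(\rho^n+\rho^{-2}\int_{B_\rho(x_*)}|W|\Big).
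\end{equation}
Let $\e$ be given by Theorem \ref{theorem:flat} for this $\eta$. Fix $\rho$ so small that \eqref{eq:big} holds, and that in $B_{2\rho}(x_*)$ the set $\{W=0\}$ lies within $\e\rho/2$ of its tangent plane $\Pi$ at $x_*$.

\emph{Step 3: flatness.} Let $t_j\in J_j$ divide $\mu_j(B_{\rho/4}(x_*)\times J_j)$ into two equal parts. By the argument of Step 2, along a subsequence $\int_{q_j}^{t_j}u_j$ converges to a harmonic function $W_*\not\equiv0$ with $W_*^\pm\le W^\pm$. The convergence is locally uniform by \eqref{eq:int2}. By the strong maximum principle and analyticity, $\pm W_*>0$ in $\{\pm W>0\}$.

On compact subsets of $\{W>0\}$, $W_{-,j}\to0$ uniformly by \eqref{eq:mean}. On such a set, $\int_{q_j}^tu_j$ therefore has a positive lower bound, independent of $t\in[t_j,q_j']$ and of large $j$. Theorem \ref{theorem:pure}(b) shows that $\chi_j(t)=1$ there for all these $t$, if $j$ is large. Likewise $\chi_j(t)=0$ on compact subsets of $\{W<0\}$. Thus, after a rigid motion and rescaling by $\rho$, Theorem \ref{theorem:flat} applies on $[t_j,q_j']$ with the fixed plane $\Pi$. It gives
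\[
\limsup_{j\to\infty}\mu_j\big(\Sigma_j\cap(B_{\rho/4}(x_*)\times[t_j,q_j'])\big)\le\eta\Big(\rho^n+\rho^{-2}\int_{B_\rho(x_*)}|W|\Big).
\]
By \eqref{eq:cells} and the choice of $t_j$, the left side is at least $\frac12\Delta|W|(B_{\rho/4}(x_*))$. This contradicts \eqref{eq:big}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{ACS1} I. Athanasopoulos, L. Caffarelli and S. Salsa, \emph{Regularity of the free boundary in parabolic phase-transition problems}, Acta Math. 176 (1996).

\bibitem{ACS2} I. Athanasopoulos, L. Caffarelli and S. Salsa, \emph{Phase transition problems of parabolic type: flat free boundaries are smooth}, Comm. Pure Appl. Math. 51 (1998).

\bibitem{C77} L. Caffarelli, \emph{The regularity of free boundaries in higher dimensions}, Acta Math. 139 (1977).

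\bibitem{C98} L. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998).

\bibitem{CE} L. Caffarelli and L. C. Evans, \emph{Continuity of the temperature in the two-phase Stefan problem}, Arch. Ration. Mech. Anal. 81 (1983).

\bibitem{CKL} L. Caffarelli, A. Karakhanyan and F.-H. Lin, \emph{The geometry of solutions to a segregation problem for nondivergence systems}, J. Fixed Point Theory Appl. 5 (2009).

\bibitem{CJK} S. Choi, D. Jerison and I. Kim, \emph{Regularity for the one-phase Hele-Shaw problem from a Lipschitz initial surface}, Amer. J. Math. 129 (2007).

\bibitem{CK} S. Choi and I. Kim, \emph{The two-phase Stefan problem: regularization near Lipschitz initial data by phase dynamics}, Anal. PDE 5 (2012).

\bibitem{DS} D. De Silva, \emph{Free boundary regularity for a problem with right hand side}, Interfaces Free Bound. 13 (2011).

\bibitem{DFS} D. De Silva, N. Forcillo and O. Savin, \emph{Perturbative estimates for the one-phase Stefan problem}, Calc. Var. Partial Differential Equations 60 (2021).

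\bibitem{DB} E. DiBenedetto, \emph{Continuity of weak solutions to certain singular parabolic equations}, Ann. Mat. Pura Appl. 130 (1982).

\bibitem{Du} G. Duvaut, \emph{R\'esolution d'un probl\`eme de Stefan}, C. R. Acad. Sci. Paris S\'er. A 276 (1973).

\bibitem{FRS} A. Figalli, X. Ros-Oton and J. Serra, \emph{The singular set in the Stefan problem}, J. Amer. Math. Soc. 37 (2024).

\bibitem{GS} M. Goering and A. Skorobogatova, \emph{On the geometric properties of multi-operator two-phase elliptic measure}, arXiv:2509.04189.

\bibitem{GZ} I. G. G\"otz and B. B. Zaltzman, \emph{Nonincrease of mushy region in a nonhomogeneous Stefan problem}, Quart. Appl. Math. 49 (1991).

\bibitem{KPT} C. Kenig, D. Preiss and T. Toro, \emph{Boundary structure and size in terms of interior and exterior harmonic measures in higher dimensions}, J. Amer. Math. Soc. 22 (2009).

\bibitem{Kim} S. Kim, \emph{Nodal sets for broken quasilinear partial differential equations with Dini coefficients}, arXiv:2006.13366.

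\bibitem{KLS} S. Kim, K.-A. Lee and H. Shahgholian, \emph{Nodal sets for ``broken'' quasilinear PDEs}, Indiana Univ. Math. J. 68 (2019).

\bibitem{Ko} H. Koch, \emph{Classical solutions to phase transition problems are smooth}, Comm. Partial Differential Equations 23 (1998).

\bibitem{Li} G. M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.

\bibitem{Me} A. M. Meirmanov, \emph{The Stefan Problem}, de Gruyter, 1992.

\bibitem{MP} M. Mourgoglou and C. Puliatti, \emph{Blow-ups of caloric measure in time varying domains and applications to two-phase problems}, arXiv:2008.06968.

\bibitem{No} R. H. Nochetto, \emph{A class of non-degenerate two-phase Stefan problems in several space variables}, Comm. Partial Differential Equations 12 (1987).

\bibitem{Ol} O. A. Ole\u{\i}nik, \emph{A method of solution of the general Stefan problem}, Soviet Math. Dokl. 1 (1960).

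\bibitem{PSU} A. Petrosyan, H. Shahgholian and N. Uraltseva, \emph{Regularity of Free Boundaries in Obstacle-Type Problems}, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
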